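\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\V}{\mathcal V}
\newcommand{\bb}{\mathfrak b}
\newcommand{\ve}{\varepsilon}
\newcommand{\bxi}{\bar\xi}
\newcommand{\Wedge}{{\textstyle\bigwedge_{-1}}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\disc}{\operatorname{disc}}
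\newcommand{\CT}{\operatorname{CT}}
\newcommand{\Res}{\operatornamewithlimits{Res}}
\newcommand{\rsum}{\sideset{}{^{\mathrm{reg}}}\sum}

\begin{document}
\title[K-theoretic Donaldson invariants in arbitrary rank]
{K-theoretic Donaldson invariants in arbitrary rank and at arbitrary Chern-Simons level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $K$-theoretic Donaldson invariants of a surface are the Euler characteristics of the determinant line bundles $\lambda(v)$ on its moduli spaces of sheaves. G\"ottsche, Nakajima and Yoshioka computed their wallcrossing for sheaves of rank $2$ and classes $v$ of rank $0$. We remove both restrictions. For every rank $r$ and every $v$ we give a closed formula for the wallcrossing terms by means of a hyperelliptic curve of genus $r-1$. When $|\rk(v)|>r$ this curve is the normalization of a singular Seiberg-Witten curve, and the singular points enter the formula. On every rational surface other than $\PP^2$ we then determine the invariants themselves, for all ranks, Chern classes, polarizations and determinant line bundles.
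\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper takes up the main theorem of \cite{GNY}. Let $X$ be a simply connected projective surface with $p_g=0$, and let $\lambda(v)$ be the determinant line bundle attached to $v\in K(X)$ on a moduli space of semistable sheaves of rank $r$. For $r=2$ and $\rk(v)=0$, G\"ottsche, Nakajima and Yoshioka expressed the jump of $\chi(\lambda(v))$ across a good wall by elliptic functions. For $\rk(v)=\pm1$ they obtained a formula in terms of the Seiberg-Witten prepotential, assuming conjectural blowup equations, and asked how to make it explicit.

The reason for these restrictions is that $m=-\rk(v)$ is the Chern-Simons level of the Nekrasov partition function. The blowup equations and the Seiberg-Witten curves used in \cite{GNY} are confined to $|m|\le r$, and the subleading terms of the partition function were found there only for $r=2$. In particular the high powers of an ample determinant line bundle with $\rk(v)\neq0$ are out of reach of that method.

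Nakajima and Yoshioka later proved blowup equations with Chern-Simons term in this range \cite{NY}. The formula for $r=2$, $m=0$ was applied to rational surfaces in \cite{GY},\cite{G}, and was rederived from the path integral in \cite{KMMTZ}. For $r=1$, that is for Hilbert schemes of points, all levels are understood: the series of \cite{EGL} were determined in \cite{GM}, and the last of them very recently in \cite{LLS}. In higher rank there are general wallcrossing theories \cite{Moc},\cite{J},\cite{KM}, which do not evaluate the wallcrossing terms. There are also conjectures for $p_g>0$ \cite{GK}, and a physical residue formula for the equivariant Donaldson invariants of toric surfaces \cite{BBST}.

Our main result, Theorem~\ref{thm:main}, evaluates the generating function of the wallcrossing terms for {\it all\/} $r$ and {\it all\/} $v$. Up to an elementary normalization it is
\[
 \exp(\Pi)\;\cA^{-e(X)/2}\,\cD^{\sigma(X)/4}\,\cM^{(K^2-2\chi(\oo_X))/4}
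 \exp\Big(\frac{m\chi(\oo_X)-KD}{4}\,\bb\Big).
\]
Here $D$ is a divisor class determined by $v$, and the other ingredients belong to a hyperelliptic curve of genus $r-1$. The quadratic form $\Pi$ is built from its periods and its prime form, $\cA$ is a determinant of periods, and $\cD$, $\cM$, $\bb$ are elementary functions of its equation. For $|m|<r$ the last two factors are trivial, and the powers of $\cA$ and $\cD$ have the shape expected in physics \cite{MM}. For $|m|>r$ the curve is the normalization of a curve of arithmetic genus $|m|-1$, whose singular points contribute to $\Pi$ and to $\cM$.

There are three consequences.
\begin{enumerate}
\item For $r=2$ and $p_g=q=0$ we obtain the wallcrossing formula for every determinant line bundle and every wall, good or not (Theorem~\ref{thm:wall}). Proposition~\ref{prop:rank2} answers the question about $\rk(v)=\pm1$.
\item For any $r$ and $p_g=q=0$ we obtain the wallcrossing of highest order, which occurs where $r-1$ walls meet (Theorem~\ref{thm:wall}).
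\item On a rational surface other than $\PP^2$ we obtain the invariants themselves, and hence their jump across every single wall (Theorem~\ref{thm:rational}). There is no condition on the rank, the Chern classes, the polarization or $v$, and strictly semistable sheaves are allowed.
\end{enumerate}
We do not compute the invariants of $\PP^2$, which has no walls. For non-rational surfaces and $r\ge3$ we do not compute the wallcrossing of lower order.

In place of blowup equations we use Nekrasov's $qq$-character identity \cite{N} with an arbitrary potential. Its leading order gives a curve, as in \cite{NO},\cite{MN}. Higher orders of such identities were studied in \cite{BGG}, and our integration of the second order is modelled on computations for matrix models \cite{EKK},\cite{Ch}. For rational surfaces we start from the chamber of a ruling, as was done for Betti numbers in \cite{Y},\cite{Moz}. In that chamber we prove an analogue of the formula of Jeffrey and Kirwan for curves \cite{JK}. The idea of deriving such a formula from pairs and regularized sums is taken from Bu's work on curves \cite{Bu}.

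Sect.~\ref{sec:background} fixes notation and states the results which we quote. In Sect.~\ref{sec:Hilb} we define the wallcrossing terms in rank $r$ and relate them to the invariants. Sect.~\ref{sec:comparison} expresses them by the partition function, and Sect.~\ref{sec:explicit} evaluates them. Sect.~\ref{sec:rational} deals with rational surfaces.

\section{Background Material}\label{sec:background}

Throughout, $X$ is a smooth projective surface over $\C$ with canonical class $K$, Euler number $e(X)$ and signature $\sigma(X)$. A product of two divisor classes means their intersection number. We put $[z]:=e^{z/2}-e^{-z/2}$.

\subsection{$K$-theoretic Donaldson invariants}
For a family $\E$ of sheaves on $X$ and $v\in K(X)$ let $\lambda_\E(v):=\det\pi_!(\E\otimes v)$, where $\pi$ is the projection to the base. Whenever moduli spaces are discussed we assume $p_g(X)=q(X)=0$. A {\it class\/} is a triple $c=(r,c_1,c_2)$ with $r>0$, and $\disc(c):=2rc_2-(r-1)c_1^2$. If $c$ is the sum of classes $\beta_j$ of ranks $r_j$, then
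\begin{equation}\label{eq:disc}
 \frac{\disc(c)}r=\sum_j\frac{\disc(\beta_j)}{r_j}-\sum_jr_j\bxi_j^{\,2},
 \qquad \bxi_j:=\frac{c_1(\beta_j)}{r_j}-\frac{c_1}r .
\end{equation}
For $H$ ample we put $\mu_H(c):=c_1H/r$. We write $\beta>_Hc$ if $\beta$ has larger reduced Hilbert polynomial than $c$.

Let $\mathfrak M_H(c)$ be the derived stack of Gieseker semistable sheaves. It is quasi-smooth. For $v$ with $\chi(c\otimes v)=0$ we define
\[
 \chi^H_c(v):=\chi(\mathfrak M_H(c),\lambda_\E(v)).
\]
If all semistable sheaves are unobstructed (for instance if $KH<0$) and $\lambda(v)$ descends to the coarse moduli space, this is the Euler characteristic on that space, as in \cite{GNY}. If all semistable sheaves are stable, it is the virtual Euler characteristic proposed in \cite[\S1.3]{GNY}.

\subsection{Non-abelian localization}\label{subsec:NAL}
We use the following theorem of Halpern-Leistner \cite{HL}, which is due to Teleman and Woodward \cite{TW} in the smooth case.

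\begin{Theorem}\label{thm:NAL}
Let $\mathfrak X$ be a quasi-compact quasi-smooth derived stack with affine diagonal. Suppose it has a $\Theta$-stratification whose centres $\mathfrak Z_i$ have proper good moduli spaces. Then for every perfect complex $F$
\[
 \chi(\mathfrak X,F)=\sum_i\chi\big(\mathfrak Z_i,F/\Wedge N_i^\vee\big).
\]
Here $N_i$ is the moving part of the tangent complex, and the inverse is expanded in the direction of the weights of the functions on the stratum.
\end{Theorem}

For an open substack $\mathfrak U$ of a stack of torsion free sheaves write $\delta_{\mathfrak U}(F):=\chi(\mathfrak U,F)$. Given such stacks $\mathfrak U_1,\dots,\mathfrak U_s$ with universal sheaves $\E_j$, and characters $e_j=e^{a_j}$, put
\begin{equation}\label{eq:N}
 \E:=\bigoplus_j\E_je_j,\qquad
 N:=-\sum_{i\ne j}R\mathcal Hom_\pi(\E_ie_i,\E_je_j),
\end{equation}
\[
 (\delta_{\mathfrak U_1}*\dots*\delta_{\mathfrak U_s})(F):=
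 \CT\chi\Big(\prod_j\mathfrak U_j,\ F(\E)/\Wedge N^\vee\Big).
\]
Here $\CT$ is the constant term of the expansion in the region $|e_1|\gg\dots\gg|e_s|$. Theorem~\ref{thm:NAL} says that, if $\mathfrak U$ is a finite union of Harder-Narasimhan strata, then $\delta_{\mathfrak U}$ is the sum of the corresponding products. This may be applied inside a longer product, because each weight space of $1/\Wedge N^\vee$ is a perfect complex. See \cite{KM} for a systematic account of the product $*$.

Such relations are solved by the following combinatorial formula \cite{R}. Let $>$ be the ordering of classes by slope or by reduced Hilbert polynomial. If $g_c=\sum_{\beta_1>\dots>\beta_s}g^>_{\beta_1}\cdots g^>_{\beta_s}$ in an associative algebra, then
\begin{equation}\label{eq:Reineke}
 g^>_c=\sum_{\beta_1+\dots+\beta_i>c\ \text{for all } i<s}(-1)^{s-1}g_{\beta_1}\cdots g_{\beta_s}.
\end{equation}
Both sums run over decompositions $c=\beta_1+\dots+\beta_s$.

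\subsection{Nekrasov partition function}\label{subsec:Nek}
Fix $a_1,\dots,a_r\in\C$ and small discs $U_\alpha$ centred at the $a_\alpha$, with closures disjoint modulo $2\pi i$. Put $U:=\bigcup U_\alpha$. A {\it potential\/} $Q$ is given on $\overline U_\alpha$ by a parameter $q_\alpha$ times a nowhere vanishing holomorphic function. Let $\ve_1,\ve_2$ be the tangent weights of $\C^2$, and put $k:=-\ve_1-\ve_2$, $p:=\ve_1\ve_2$. For a character we write $[\sum n_je^{w_j}]:=\prod[w_j]^{n_j}$.

Let $\lambda$ be an $r$-tuple of Young diagrams. The box $\square=(i,j)$ of the $\alpha$-th diagram has centre $z_\square:=a_\alpha-(i-\frac12)\ve_1-(j-\frac12)\ve_2$. The framed sheaf labelled by $\lambda$ has derived fibre at the origin and tangent space
\[
 E_\lambda=\sum_\alpha e^{a_\alpha}-[\ve_1][\ve_2]\sum_{\square\in\lambda}e^{z_\square},
 \qquad
 T_\lambda=e^{-k/2}\,\frac{E_\emptyset^\vee E_\emptyset-E_\lambda^\vee E_\lambda}{[\ve_1][\ve_2]}.
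\]
We define power series in $q=(q_\alpha)$ by
\begin{equation}\label{eq:Z}
 Z(a,Q):=\sum_\lambda\frac{\prod_{\square\in\lambda}(-1)^rQ(z_\square)}{[T_\lambda]},
 \qquad \F(a,Q):=p\log Z(a,Q).
\end{equation}
We write $\langle\ \rangle$ for the average over $\lambda$ with these weights, and $\partial_g$ for the derivative at $t=0$ along $Q\mapsto Qe^{tg}$.

\subsection{Variational formulas}\label{subsec:Rauch}
Let $C$ be the double cover of the projective line with coordinate $x=e^z$, branched at $2r$ distinct points $z=b_j$. Let $\iota$ be its involution and put $y^2:=\prod_j[z-b_j]$. Choose a symplectic basis of cycles with $A$-cycles $A_1,\dots,A_{r-1}$. Let $\omega_\alpha$ be the normalized holomorphic differentials and $\tau$ the period matrix. Let $E$ be the prime form and $B=d\,d'\log E$ the bidifferential with vanishing $A$-periods \cite{Fay}. We put
\begin{equation}\label{eq:ADb}
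 \cA:=\det\Big(\int_{A_\alpha}\frac{e^{(j-r/2)z}dz}{y}\Big)_{\alpha,j=1}^{r-1},\qquad
 \cD:=\prod_{i<j}[b_i-b_j],\qquad \bb:=\sum_jb_j .
\end{equation}
Define $S_j$ by $B=((w-w')^{-2}+S_j/6+\cdots)\,dw\,dw'$ in the coordinate $w=(z-b_j)^{1/2}$. Rauch's formulas, with residues taken on $C$ at the point over $b_j$, are
\begin{equation}\label{eq:Rauch}
\begin{gathered}
 \frac{\partial B(P,P')}{\partial b_j}=\Res\frac{B(P,\cdot)B(P',\cdot)}{dz},\qquad
 \frac{\partial\omega_\alpha(P)}{\partial b_j}=\Res\frac{B(P,\cdot)\,\omega_\alpha}{dz},\\
 \frac{\partial\tau_{\alpha\beta}}{\partial b_j}=2\pi i\Res\frac{\omega_\alpha\omega_\beta}{dz}.
\end{gathered}
\end{equation}
The formula for the Bergman tau function of a hyperelliptic curve reads
\begin{equation}\label{eq:Bergman}
 \frac{\partial}{\partial b_j}\log(\cA\,\cD^{1/4})=-\frac{S_j}{12}.
\end{equation}
See \cite{KK} for both. There \eqref{eq:Bergman} is stated in the coordinate $x$, in which the tau function is $\cA\cD^{1/4}e^{\bb/8}$. The Schwarzian derivative of the change of local parameter adds $3/2$ to $S_j$, and this cancels the factor $e^{\bb/8}$.

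\section{The wallcrossing in terms of Hilbert schemes}\label{sec:Hilb}

\subsection{The wallcrossing term}
Let $\xi=(\xi_1,\dots,\xi_r)\in\operatorname{Pic}(X)^r$ and $n\in\Z_{\ge0}^r$. On $X^{[n]}:=\prod X^{[n_\alpha]}$ we have the families $\E_\alpha:=\mathcal I_\alpha\otimes\xi_\alpha$, where $\mathcal I_\alpha$ is the universal ideal sheaf. Their classes $\gamma_\alpha=(1,\xi_\alpha,n_\alpha)$ form a tuple $\gamma$.

\begin{Definition}
With $\E$ and $N$ as in \eqref{eq:N}, the {\it wallcrossing term\/} of $v\in K(X)$ is
\[
 \Delta_\gamma=\Delta_{\xi,n}:=\chi\big(X^{[n]},\lambda_\E(v)/\Wedge N^\vee\big)\in\Q(e_1,\dots,e_r).
\]
For $n=0$ it is $\prod_\alpha e_\alpha^{\chi(\xi_\alpha\otimes v)}\prod_{\alpha\ne\beta}(1-e_\alpha/e_\beta)^{\chi(\xi_\beta-\xi_\alpha)}$. We put
\[
 Z_X:=\sum_nq_1^{n_1}\cdots q_r^{n_r}\,\Delta_{\xi,n}/\Delta_{\xi,0}.
\]
\end{Definition}

For $r=2$ and $e_1=e_2^{-1}=T^{1/2}$ the $\Delta_{\xi,n}$ are the summands of the wallcrossing term of \cite[\S2.1]{GNY}. With $c_1=\sum\xi_\alpha$ we use the notation
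\begin{equation}\label{eq:mD}
 \bxi_\alpha:=\xi_\alpha-\frac{c_1}r,\qquad m:=-\rk(v),\qquad
 D:=-c_1(v)+\frac mr\,c_1-\frac{r+m}2\,K .
\end{equation}

\subsection{The wallcrossing formula}
Fix a class $c$. For a class $\beta$ let $\Theta_\beta(H)$ be $1$ if $\beta>_Hc$, and $0$ otherwise. This is the step function of the wall defined by $\beta$.

\begin{Theorem}\label{thm:wall}
Assume $p_g=q=0$, and let $\chi(c\otimes v)=0$.

\textup{(1)} Let $H_0$ be ample. For $H$ near $H_0$,
\[
 \chi^H_c(v)=(-1)^{r-1}\sum_\gamma\prod_{i=1}^{r-1}\Theta_{\gamma_1+\dots+\gamma_i}(H)\,\CT\Delta_\gamma+\cdots,
\]
where the dots stand for a polynomial of degree at most $r-2$ in the step functions. The sum is over the finitely many $\gamma$ with $\sum\gamma_\alpha=c$ and $\bxi_\alpha H_0=0$ for all $\alpha$.

\textup{(2)} Let $r=2$, and let $H_+$, $H_-$ be ample classes which lie on no wall. Then
\[
 \chi^{H_+}_c(v)-\chi^{H_-}_c(v)=
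 \sum_{\substack{\gamma_1+\gamma_2=c\\ \bxi_1H_+>0>\bxi_1H_-}}\ \Res_{a_2=a_1}\Delta_\gamma\,da_2 .
\]
\end{Theorem}

\begin{proof}
Let $g_\beta$ be the functional $\delta_{\mathfrak U}$ of the stack of $\mu_{H_0}$-semistable sheaves of class $\beta$. By \eqref{eq:disc}, Bogomolov's inequality and the Hodge index theorem, $c$ has finitely many decompositions into classes of such sheaves with equal slopes. For $H$ near $H_0$, each of the stacks involved is the union of the Harder-Narasimhan strata for $H$ whose factors have this $H_0$-slope \cite[\S4.C]{HuL}. So \eqref{eq:Reineke} applies. A term with $s$ factors carries $s-1$ step functions, and the terms with $s=r$ are those displayed. This proves (1).

For $r=2$ the dots are constant. The step functions with $\bxi_1$ numerically trivial are constant too. Thus on crossing a wall the term $-\CT\Delta_{(\gamma_1,\gamma_2)}$ replaces $-\CT\Delta_{(\gamma_2,\gamma_1)}$. These come from the expansions of one rational function of $e_2/e_1$ at $0$ and at $\infty$. Its only other pole is at $1$, so the residue theorem gives (2).
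\end{proof}

\section{Comparison with the partition function}\label{sec:comparison}

Put $P(z):=\prod_\alpha[z-a_\alpha]$ and $Y_\lambda(z):=[e^zE_\lambda^\vee]$. Since $(\log[z])''=-[z]^{-2}$, we have
\begin{equation}\label{eq:gz}
 \log\frac{Y_\lambda(z)}{P(z)}=p\sum_{\square\in\lambda}g_z(z_\square),\qquad
 g_z(z'):=\frac{[\ve_1\partial_z][\ve_2\partial_z]}{\ve_1\ve_2\,\partial_z^2}\,\frac1{[z-z']^2}.
\end{equation}
So inserting $Y_\lambda(z)^{\pm1}$ amounts to a change of potential:
\begin{equation}\label{eq:cumulant}
 \langle Y_\lambda(z)^{\pm1}\rangle=P(z)^{\pm1}
 \exp\Big(\sum_{j\ge1}\frac{(\pm1)^jp^{j-1}}{j!}\,\partial_{g_z}^j\F\Big).
\end{equation}
The next lemma is due to Nekrasov \cite{N}. We recall the proof in order to fix the signs.

\begin{Lemma}\label{lem:qq}
Each coefficient of $\big\langle Y_\lambda(z+\frac k2)+Q(z)/Y_\lambda(z-\frac k2)\big\rangle$ is holomorphic for $z\in U$.
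\end{Lemma}

\begin{proof}
Take $\ve_1,\ve_2$ small and generic. The two terms have simple poles at the centres of the removable and of the addable boxes of $\lambda$ respectively. If $\lambda'=\lambda\cup\square$, then $T_{\lambda'}-T_\lambda=e^{-k/2}(e^{z_\square}E_\lambda^\vee+e^{-z_\square}E_{\lambda'})$. Hence
\[
 \lim_{z\to z_\square}Y_\lambda(z-\tfrac k2)\,Y_{\lambda'}(z+\tfrac k2)=(-1)^{r+1}[T_{\lambda'}]/[T_\lambda].
\]
So at $z_\square$ the residue of the first term for $\lambda'$ cancels that of the second term for $\lambda$.
\end{proof}

\begin{Lemma}\label{lem:regular}
For every potential, the coefficients of $\F$ are power series in $k$ and $p$.
\end{Lemma}

\begin{proof}
The coefficient $\F_n$ of $q^n$ is a series of homogeneous symmetric rational functions of $\ve_1,\ve_2$, with degrees bounded below. We show by induction on $|n|$ that they are polynomials. By Lemma~\ref{lem:qq}, \eqref{eq:cumulant} and induction, the polar part of
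\[
 P(z)\sum_{j\ge1}\frac{p^{j-1}}{j!}\,\partial^j_{g_z}\F_n
\]
at each $a_\alpha$ is a power series in $\ve_1,\ve_2$. Suppose that $\F'$ is the lowest homogeneous component of $\F_n$ which fails to be polynomial for some potential. Looking at its degree, we see that the polar part of $P(z)\,\partial_{[z-\cdot]^{-2}}\F'$ is polynomial. Hence so is the coefficient of $(z-a_\alpha)^{-2}$ in $\partial_{[z-\cdot]^{-2}}\F'$. This coefficient is $n_\alpha\F'$, a contradiction.
\end{proof}

\begin{Proposition}\label{prop:compare}
Let $Q(z)=(-1)^rq_\alpha e^{mz}$ on $U_\alpha$. For every smooth projective surface,
\[
 \log Z_X=\int_X\F\big(a+\bxi+\tfrac k2,\ Qe^{D-mk/2}\big)\Big|_{k=K,\ p=c_2(X)} .
\]
\end{Proposition}

\begin{proof}
First let $X$ be a disjoint union of toric surfaces, and lift $\xi$ and $v$ to equivariant classes. By localization the equivariant series $Z_X$ is a product over the fixed points of $X$. At such a point $K$ restricts to $k$. A tuple $\lambda$ contributes $1/\Wedge T_\lambda^\vee=e^{-rk|\lambda|/2}/[T_\lambda]$, with $a$ replaced by $a+\xi$. The line bundle $\lambda_\E(v)$ contributes $\exp(m(z_\square-k/2)-c_1(v))$ for each box. So the local factor is
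\[
 Z\big(a+\xi,\ Qe^{-c_1(v)-(r+m)k/2}\big)=Z\big(a+\bxi+\tfrac k2,\ Qe^{D-mk/2}\big),
\]
where we translated all $a_\alpha$ by $k/2-c_1/r$. By Lemma~\ref{lem:regular} the sum of the logarithms is an equivariant integral over $X$, and we pass to the nonequivariant limit.

For fixed $r$ and $m$, each coefficient of $Z_X$ is a universal polynomial in $e(X)$ and the intersection numbers of $K$, $c_1(v)$ and the $\xi_\alpha$. This is \cite[Thm.~4.1]{EGL}, in the version for products of Hilbert schemes of \cite[\S5]{GNY1} and \cite[\S2.2]{GK}. The same is clear for the right hand side. Disjoint unions of toric surfaces give a Zariski dense set of values of these numbers.
\end{proof}

\section{Explicit formulas in terms of the Seiberg-Witten curve}\label{sec:explicit}

\subsection{The curve at arbitrary level}
Let $\Omega$ be the complement of $U$ in the projective line with coordinate $x=e^z$. Put $\oint_\alpha:=\frac1{2\pi i}\int_{\partial U_\alpha}$ and $\oint:=\sum_\alpha\oint_\alpha$. Let $\oo$ be the space of holomorphic functions on $\overline U$. Let $\HH$ be the space of holomorphic functions $\rho$ on $\Omega$ which vanish at $x=0,\infty$ and satisfy $\oint_\alpha\rho\,dz=0$ for all $\alpha$. By Cauchy's formula, the space of functions holomorphic near $\partial U$ is $\HH\oplus P^{-1}\oo$.

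\begin{Lemma}\label{lem:curve}
For every potential there is a unique power series $\rho$ in $q$, with coefficients in $\HH$ and without constant term, such that $Y:=Pe^\rho$ satisfies
\begin{equation}\label{eq:SW}
 T:=Y+Q/Y\in\oo .
\end{equation}
It converges for small $q$.
\end{Lemma}

\begin{proof}
The condition says that $-\rho$ is the $\HH$-component of $e^\rho-1-\rho+Qe^{-\rho}/P^2$. This determines $\rho$ recursively. Convergence follows from the implicit function theorem in the Banach algebra of bounded holomorphic functions on a thin neighbourhood of $\partial U$.
\end{proof}

From now on $Q=(-1)^rq_\alpha e^{mz}$, with $q_\alpha$ small and nonzero. As $T$ is close to $P$, each of $T\pm2\sqrt Q$ has one simple zero in $U_\alpha$. Call these $2r$ zeros $b_j$. Then
\begin{equation}\label{eq:M}
 T^2-4Q=M^2y^2,\qquad Y-Q/Y=My,
\end{equation}
with $y$ as in \S\ref{subsec:Rauch} and $M\in\oo$ close to $1$. We put $\cM:=\prod_jM(b_j)$.

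Let $C$ be the curve branched at the $b_j$. Over $\Omega$ it has two sheets, and we write $x_+,x_-$ for the two points above $x$. All contours lie on the sheet $+$, where $y$ is close to $P$. We take $A_\alpha=\partial U_\alpha$, and define $G(z,z')\,dz\,dz':=B(z_-,z'_+)$.

When all $q_\alpha$ are equal, this description is algebraic. By \eqref{eq:SW} and \eqref{eq:M}, the functions $x^{r/2}T$ and $M$ extend to Laurent polynomials in $x$. Looking at $x=0,\infty$ we find the following.
\begin{enumerate}
\item If $|m|<r$, then $M=1$ and $\bb=2\sum a_\alpha$. Equation \eqref{eq:SW} is the Seiberg-Witten curve of \cite[App.~A]{GNY}, with $a_\alpha=\oint_\alpha z\,d\log Y$.
\item If $|m|=r$, then $M$ is independent of $x$.
\item If $|m|>r$, then $M$ is a polynomial of degree $|m|-r$ in $x$ or in $x^{-1}$. Equation \eqref{eq:SW} defines a curve of arithmetic genus $|m|-1$ which is singular over the zeros of $M$, and $C$ is its normalization.
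\end{enumerate}

\subsection{The main formula}
Put $\delta:=\sum q_\alpha\,\partial/\partial q_\alpha$. We write $\Psi\doteq\Psi'$ if $\delta\log(\Psi/\Psi')$ is independent of $q$. As $Z_X$ has constant term $1$, a relation $Z_X\doteq\Psi$ determines it: $Z_X(q)$ is $\Psi(q)$ divided by the coefficient of the leading power of $t$ in $\Psi(tq)$, $t\to0$.

Consider the $H^2(X)$-valued function $V(z):=Dz-K\log M(z)$, and put
\begin{equation}\label{eq:Pi}
\begin{split}
 \Pi:={}&\frac12\oint\!\oint V(z)V(z')\,G(z,z')\,dz\,dz'\\
 &-2\pi i\sum_{\alpha<r}\bxi_\alpha\oint V\omega_\alpha
 -\pi i\sum_{\alpha,\beta<r}\tau_{\alpha\beta}\,\bxi_\alpha\bxi_\beta .
\end{split}
\end{equation}

\begin{Theorem}\label{thm:main}
For every smooth projective surface $X$, every $r\ge1$, every $\xi\in\operatorname{Pic}(X)^r$ and every $v\in K(X)$,
\[
 Z_X\doteq\exp(\Pi)\;\cA^{-e(X)/2}\,\cD^{\sigma(X)/4}\,\cM^{(K^2-2\chi(\oo_X))/4}
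 \exp\Big(\frac{m\chi(\oo_X)-KD}{4}\,\bb\Big).
\]
\end{Theorem}

If all $q_\alpha$ are equal, $dV$ is a rational differential with simple poles at $0$, $\infty$ and the zeros of $M$. Let $d_x\in H^2(X)$ be its residue at $x$. For $\Psi$ holomorphic on $\Omega$ we have $\oint V\,d\Psi=\sum_xd_x\Psi(x)$, and the periods of $\omega_\alpha$ change this only by a constant. So the integrals in \eqref{eq:Pi} can be carried out.

\begin{Corollary}\label{cor:prime}
If $q_1=\dots=q_r$, then in Theorem~\ref{thm:main}
\[
 \exp(\Pi)\doteq
 \exp\Big(-\pi i\sum_{\alpha,\beta<r}\tau_{\alpha\beta}\bxi_\alpha\bxi_\beta
 -2\pi i\sum_{\alpha<r}\sum_x\bxi_\alpha d_x\int^{x_+}\!\omega_\alpha\Big)
 \prod_{x,x'}E(x_+,x'_-)^{d_xd_{x'}/2}.
\]
\end{Corollary}

The next two subsections prove Theorem~\ref{thm:main}.

\subsection{Expansion of the $qq$-character}
We treat $k$, $D$, $\bxi_\alpha$ as scalars of degree $1$ with $\sum\bxi_\alpha=0$, and give $p$ degree $2$. Thus $V=Dz-k\log M$. By Proposition~\ref{prop:compare} we have to find the degree $2$ part $\F^{(2)}$ of $\F$ at the argument $(a+\bxi+\frac k2,Qe^{D-mk/2})$. At this argument expand $\langle\log Y_\lambda(z)\rangle=\Phi_0+\Phi_1+\Phi_2+\cdots$ by degree. By \eqref{eq:gz},
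\begin{equation}\label{eq:PhiH}
 \Phi_0-\log P\in\HH,\qquad
 \Phi_1+\sum_\alpha(\bxi_\alpha+\tfrac k2)(\log[z-a_\alpha])'\in\HH,\qquad \Phi_2\in\HH .
\end{equation}
We write $\approx$ for equality up to a term independent of $q$. Since $\oint z\,g_z\,dz=1$, we have
\begin{equation}\label{eq:dF}
 \delta\F^{(2)}\approx\oint z\,\Phi_2\,dz .
\end{equation}

In degree $0$, Lemma~\ref{lem:qq} and \eqref{eq:cumulant} give \eqref{eq:SW} for $e^{\Phi_0}$. Hence $\Phi_0=\log Y$. Put
\[
 \varphi:=\log(Y/\sqrt Q),\qquad t:=\coth\varphi=\frac T{My},\qquad\text{so that}\quad
 2\sinh\varphi=My/\sqrt Q .
\]
Near $\partial U$ the function $y$ is analytic in $q$ and equals $P$ at $q=0$. So the functions near $\partial U$ also decompose as $\HH\oplus y^{-1}\oo$, analytically in $q$. Consequently the linear conditions below have unique formal solutions, and these converge. Note that $y^{-1}\oo\,dz$ is the space of $\iota$-odd holomorphic differentials on the part of $C$ over $\overline U$.

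The degree $0$ part of $\partial_{g_z}\partial_{g_{z'}}\F$ is the variation of $\Phi_0(z)$ when $\log Q$ varies by $[z-z']^{-2}$. It lies in $\HH$. As $\cosh\varphi\in\oo$, every variation of $\varphi$ lies in $y^{-1}\oo$, so it is congruent to $\frac12[z-z']^{-2}$ modulo $y^{-1}\oo$. The function $G(z,z')$ has the same two properties, because
\begin{equation}\label{eq:BB}
 B(z_+,z'_+)+B(z_-,z'_+)=[z-z']^{-2}\,dz\,dz' .
\end{equation}
Hence the two are equal. From now on $G$ stands for $G(z,z)$.

By \eqref{eq:cumulant}, Lemma~\ref{lem:qq} now says that $e^{s_1+s_2}\cosh(\varphi+u_1+u_2)\in\oo$ modulo degree $3$, where
\[
\begin{aligned}
 u_1&=\Phi_1-\tfrac12D+\tfrac14mk,&\qquad u_2&=\Phi_2+\tfrac18k^2\varphi'',\\
 s_1&=\tfrac12k\varphi',& s_2&=\tfrac12ku_1'+\tfrac12pG .
\end{aligned}
\]
We divide by $\sinh\varphi$. In degree $1$ we get
\[
 \eta:=u_1+\tfrac12kt\varphi'\in y^{-1}\oo .
\]
Now $t\varphi'=(\log M)'+(\log y)'-m/2$ and $(\log(y/P))'\in\HH$. So \eqref{eq:PhiH} becomes
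\begin{equation}\label{eq:etaH}
 \eta+\tfrac12V'+\sum_\alpha\bxi_\alpha(\log[z-a_\alpha])'\in\HH .
\end{equation}
By \eqref{eq:BB} these two conditions are solved by
\begin{equation}\label{eq:eta}
 \eta\,dz=\Big(\oint G(z,z')V(z')\,dz'\Big)dz-\tfrac12dV-2\pi i\sum_{\alpha<r}\bxi_\alpha\omega_\alpha .
\end{equation}
In degree $2$ we get $u_2+s_1u_1+t(s_2+\frac12s_1^2+\frac12u_1^2)\in y^{-1}\oo$. We substitute $u_1=\eta-\frac12kt\varphi'$ and use $t'=(1-t^2)\varphi'$. The result is
\begin{equation}\label{eq:Phi2}
\begin{gathered}
 -2\Phi_2\equiv t\eta^2+k(t\eta)'+p\,tG+k^2\Xi\pmod{y^{-1}\oo},\\
 \Xi:=(\tfrac14-\tfrac12t^2)\varphi''-\tfrac34tt'\varphi' .
\end{gathered}
\end{equation}

\subsection{Integration}
The function $\delta\varphi=\delta\rho-\frac12$ lies in $y^{-1}\oo$ and has no periods. So it has a primitive $\psi\in y\oo$. Up to a locally constant function, $\psi+z/2$ is a primitive of $\delta\rho\in\HH$, which is holomorphic on $\Omega$. Therefore
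\begin{equation}\label{eq:psi}
 \oint z\,\rho_1\,dz=-2\oint\psi\,\rho_1\,dz\qquad\text{for all }\rho_1\in\HH .
\end{equation}
Since $\psi\cdot y^{-1}\oo\subset\oo$, equations \eqref{eq:dF} and \eqref{eq:Phi2} give
\begin{equation}\label{eq:four}
 \delta\F^{(2)}\approx\oint\psi\,\big(t\eta^2+k(t\eta)'+p\,tG+k^2\Xi\big)\,dz .
\end{equation}

Let $b=b_j$ and $s=z-b$. Write $\varphi=\varphi(b)+\kappa s^{1/2}(1+\kappa's+\cdots)$. Here $\varphi(b)\in\pi i\Z$ is constant, and we find
\begin{equation}\label{eq:local}
\begin{aligned}
 \psi&=\kappa s^{1/2}\big(-\delta b+(\tfrac23\delta\log\kappa-\kappa'\delta b)s+\cdots\big),\\
 t&=\kappa^{-1}s^{-1/2}\big(1+(\tfrac13\kappa^2-\kappa')s+\cdots\big),\\
 \Xi&=\tfrac1{16}\kappa^{-1}s^{-5/2}\big(5+(\tfrac13\kappa^2-\kappa')s+\cdots\big),\\
 G&=-\tfrac1{16}s^{-2}-\tfrac1{24}S_js^{-1}+\cdots .
\end{aligned}
\end{equation}
As $\varphi''\in\HH$, \eqref{eq:psi} gives $\sum_j\kappa_j^2\,\delta b_j=4\oint\psi\varphi''dz=-2\oint z\varphi''dz=2r$, which is independent of $q$. Comparing the first two terms of $2\sinh\varphi=My/\sqrt Q$ at each $b_j$, we then get
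\begin{equation}\label{eq:kappa}
\begin{aligned}
 \sum_j\delta\log\kappa_j&\approx\delta\big(\log\cM+\log\cD-\tfrac m2\bb\big),\\
 \sum_j\kappa_j'\,\delta b_j&\approx J+\delta\big(\tfrac12\log\cD-\tfrac m2\bb\big),
 \qquad J:=\sum_j(\log M)'(b_j)\,\delta b_j .
\end{aligned}
\end{equation}
We now evaluate the four terms of \eqref{eq:four}.

\subsubsection{The terms with $\eta$}
The function $\psi t$ is holomorphic with value $-\delta b_j$ at $b_j$, and $\eta^2$ has at most simple poles. So the first term is $-\sum_j\delta b_j\Res_{z=b_j}\eta^2dz$. By \eqref{eq:Rauch} and \eqref{eq:eta} this is the variation of $\Pi$ with $V$ held fixed; note that a residue on $C$ is twice the residue in $z$. The variation of $\Pi$ with the curve held fixed is $\oint\delta V\,\eta\,dz$. Thus
\begin{equation}\label{eq:T1}
 \oint\psi t\eta^2dz=\delta\Pi-\oint\delta V\,\eta\,dz .
\end{equation}
In the second term we integrate by parts. We have $t\,\delta\varphi=\delta\log M+\delta\log y-\frac12$ and $\oint\eta\,dz=0$. By \eqref{eq:etaH} the differential $(\eta+\frac12V')\,\delta\log y\,dz$ is holomorphic on $\Omega$, so $\oint\eta\,\delta\log y\,dz=\frac14\sum_jV'(b_j)\delta b_j$. Hence
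\begin{equation}\label{eq:T2}
 k\oint\psi\,(t\eta)'dz=\oint\delta V\,\eta\,dz-\tfrac14kD\,\delta\bb+\tfrac14k^2J .
\end{equation}

\subsubsection{The terms with $G$ and $\Xi$}
These are sums of residues at the $b_j$. By \eqref{eq:local},
\[
\begin{aligned}
 \Res\psi tG\,dz&=-\tfrac1{24}\delta\log\kappa+\tfrac1{24}S_j\,\delta b+\tfrac1{48}\kappa^2\delta b,\\
 \Res\psi\Xi\,dz&=\tfrac5{24}\delta\log\kappa-\tfrac14\kappa'\delta b-\tfrac1{48}\kappa^2\delta b .
\end{aligned}
\]
Using \eqref{eq:Bergman} and \eqref{eq:kappa} we obtain
\begin{align}
 \oint\psi tG\,dz&\approx\delta\big(-\tfrac12\log\cA-\tfrac16\log\cD-\tfrac1{24}\log\cM+\tfrac m{48}\bb\big),\label{eq:T3}\\
 \oint\psi\Xi\,dz&\approx\delta\big(\tfrac1{12}\log\cD+\tfrac5{24}\log\cM+\tfrac m{48}\bb\big)-\tfrac14J .\label{eq:T4}
\end{align}

When \eqref{eq:T1}--\eqref{eq:T4} are inserted in \eqref{eq:four}, the terms with $\delta V$ and with $J$ cancel. So $\delta\F^{(2)}$ is, up to a constant, $\delta$ applied to
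\[
 \Pi-\frac p2\log\cA+\frac{k^2-2p}{12}\log\cD+\frac{5k^2-p}{24}\log\cM
 +\Big(\frac{m(k^2+p)}{48}-\frac{kD}4\Big)\bb .
\]
Finally we put $k=K$ and $p=e(X)$, and use $K^2+e(X)=12\chi(\oo_X)$ and $K^2-2e(X)=3\sigma(X)$. This proves Theorem~\ref{thm:main}.\qed

\subsection{The rank $2$ case}
Let $r=2$, $q_1=q_2=\Lambda^4$ and $a_1+a_2=0$. The prime form is now given by Jacobi's $\theta_{11}$. Put $\theta':=\theta_{11}'(0)$. Let $h:=\int_{\infty_+}^{0_+}\omega_1$, on the branch which tends to $(a_1-a_2)/2\pi i$ as $\Lambda\to0$, and put
\[
 \Gamma:=\frac{\theta_{01}((1+\frac m2)h)\,\theta_{01}((1-\frac m2)h)}{\theta_{01}(\frac m2h)^2}.
\]

\begin{Proposition}\label{prop:rank2}
For every $m$, and a suitable choice of the $B$-cycle,
\begin{equation}\label{eq:Lambda}
 \Lambda^4=\frac{\theta_{11}(h)^4}{\theta_{01}(\frac m2h)^4}\,\Gamma^{m^2/2-2}.
\end{equation}
For $|m|\le1$, Theorem~\ref{thm:main} reads
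\[
 Z_X\doteq\exp\big(-\pi i\tau\bxi_1^{\,2}-2\pi ihD\bxi_1\big)\,\Gamma^{D^2/2}\,(\theta')^{\sigma(X)}
 \Big(\frac{\theta_{11}(h)^2}{(\theta')^2\,\Gamma}\Big)^{(e(X)+3\sigma(X))/4}.
\]
\end{Proposition}

Equation \eqref{eq:Lambda} determines $h$ as a power series in $\Lambda$ whose coefficients are explicit functions of $\tau$. For $m=0$ we recover the formula of \cite[\S4]{GNY}.

\begin{proof}
Write $\theta=\theta_{11}$. Let $u=\int\omega_1$, starting at a branch point in $U_1$. Let $u_0,u_\infty$ be its values at $0_+,\infty_+$, with $u_0-u_\infty=h$. For small $\Lambda$ they lie in the strip $-\frac12\operatorname{Im}\tau<\operatorname{Im}u<0$. We compare divisors and winding numbers along $A_1$, and use that $Y^2/Q=1$ at the branch points. With a constant $c_0$ this gives
\[
\begin{gathered}
 x=c_0\,\frac{\theta(u-u_0)\theta(u+u_0)}{\theta(u-u_\infty)\theta(u+u_\infty)},\\
 \frac{Y^2}Q=e^{-4\pi iu}\Big(\frac{\theta(u+u_0)}{\theta(u-u_0)}\Big)^{2+m}
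 \Big(\frac{\theta(u+u_\infty)}{\theta(u-u_\infty)}\Big)^{2-m}.
\end{gathered}
\]
Evaluating at $u=\tau/2$ shows that $\tau+(2+m)u_0+(2-m)u_\infty\in\Z$. We choose the $B$-cycle so that this integer is $0$. Then $2u_0$, $2u_\infty$ and $u_0+u_\infty$ equal $-\tau/2$ plus $(1-\frac m2)h$, $-(1+\frac m2)h$ and $-\frac m2h$ respectively. In particular $\Gamma=\theta(2u_0)\theta(2u_\infty)/\theta(u_0+u_\infty)^2$.

The values of $x^{m+2}Y^2/Q$ at $u_0$ and of $x^{m-2}Y^2/Q$ at $u_\infty$ are both $\Lambda^{-4}$. Eliminating $c_0$ gives the fourth power of \eqref{eq:Lambda}. As $\Lambda\to0$, the value of $x$ at $u=0$ tends to $e_1$, so $c_0e^{\pi ih}\to1$. The first of the two equations then gives $\theta(h)^4/\Lambda^4\to1$, which fixes the root of unity.

Next we evaluate $dz/y=\cA\,du$ at $u_0$ and at $u_\infty$ and multiply. This gives $\cA^2\doteq(\theta')^2\Gamma/\theta(h)^2$. Moreover $\cD^2$ is the discriminant of the quartic $(xy)^2$, so the classical formula for the discriminant gives $\cA^{12}\cD^2\doteq(\theta')^8$. For $|m|\le1$ we have $M=1$ and $\bb=0$, and the last assertion follows from Corollary~\ref{cor:prime}.
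\end{proof}

\section{The invariants of rational surfaces}\label{sec:rational}

In this section $X$ is a rational surface other than $\PP^2$. We choose a morphism $X\to\PP^1$ with general fibre $f\cong\PP^1$, and we fix an ample class $H$. Put $\mu_f(\beta):=c_1(\beta)f/\rk(\beta)$. We write $\beta\succ\beta'$ for the lexicographic ordering by $(\mu_f,\mu_H)$.

\subsection{The formula}
For a class $\beta$ of rank $r$ let $\mathcal T(\beta)$ be the set of tuples $\gamma$ of rank one classes with sum $\beta$ and with all $\xi_\alpha f$ equal. The lattice $\{d\in\Z^r\mid\sum d_\alpha=0\}$ acts on it by $\xi_\alpha\mapsto\xi_\alpha+d_\alpha f$. The form on $f^\perp/f$ is negative definite. So by \eqref{eq:disc} there are finitely many orbits, and none unless $\mu_f(\beta)\in\Z$ and $\disc(\beta)\ge0$.

Call a function $u$ on an orbit {\it tame\/} if the formal series $\sum_du(d)y^d$ becomes a Laurent polynomial after multiplication by a power of $\prod_{\alpha<\alpha'}(1-y_\alpha/y_{\alpha'})$. It then defines a rational function $\widehat u(y)$. If $u$ is invariant under moving a copy of $f$ from one fixed entry to another, then $\widehat u=0$. For a polynomial $R$ we define the {\it regularized sum\/}
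\[
 \rsum_du(d)\,R(d)\,y^d:=R(y\partial_y)\,\widehat u(y).
\]

For $\gamma\in\mathcal T(\beta)$ put $\varpi_i:=(\bxi_1+\dots+\bxi_i)H$. Let $u(\gamma):=1/\#\{1\le i\le r\mid\varpi_i=0\}$ if all $\varpi_i\ge0$, and $u(\gamma):=0$ otherwise. Up to scale, $\varpi_1,\dots,\varpi_{r-1}$ are affine coordinates on each orbit. So $u$ is tame, and $\widehat u$ is a combination of products of geometric series in the $y_i/y_{i+1}$. We define the operation
\begin{equation}\label{eq:P}
 \cP_\beta:=\frac1r\Res_{a_r=a_1}\cdots\Res_{a_2=a_1}\ \rsum_{\gamma\in\mathcal T(\beta)}u(\gamma).
\end{equation}
The residues are taken in the variables $a_\alpha-a_1$, with the mean $\bar a$ of the $a_\alpha$ held fixed. For $r=1$ the operation is the identity.

Now let $c=\beta_1+\dots+\beta_s$, and let $\gamma$ be a concatenation of blocks $\gamma^j\in\mathcal T(\beta_j)$. By Riemann-Roch, $\Delta_\gamma$ has the form $R(d)y^d$ along each orbit. For $\alpha$ in the $j$-th block, $y_\alpha$ is an exponential in $a_\alpha$ times $\prod_{\alpha'}[a_\alpha-a_{\alpha'}]^{2(\xi_\alpha-\xi_{\alpha'})f}$, with $\alpha'$ running over the other blocks. If all $\mu_f(\beta_j)$ are equal, then $y_\alpha=e_\alpha^{-Df}$. So we can apply $\cP_{\beta_1}\cdots\cP_{\beta_s}$, and we obtain a function of the means $\bar a_1,\dots,\bar a_s$ of the blocks.

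The one exception is the case that $Df=0$ and all $\mu_f(\beta_j)$ are equal. There we replace $v$ by $v+tv'$ and let $t\to0$, where $v'\in K(X)_\Q$ satisfies $\rk(v')=0$, $c_1(v')=H$ and $\chi(c\otimes v')=0$.

Finally put
\begin{equation}\label{eq:U}
 U(\beta_1,\dots,\beta_s):=\frac1{s!}\sum_{\varsigma\in\mathfrak S_s}\ \prod_{i=1}^{s-1}
 \big(\mathbf 1(\beta_i\succ_\varsigma\beta_{i+1})-\Theta_{\beta_1+\dots+\beta_i}(H)\big).
\end{equation}
Here $\succ_\varsigma$ is $\succ$, with a tie decided by whether $\varsigma(i)>\varsigma(i+1)$.

\begin{Theorem}\label{thm:rational}
For every class $c$, every ample $H$ and every $v$ with $\chi(c\otimes v)=0$,
\[
 \chi^H_c(v)=\sum_{s\ge1}\ \sum_{\beta_1+\dots+\beta_s=c}U(\beta_1,\dots,\beta_s)\,
 \CT\big(\cP_{\beta_1}\cdots\cP_{\beta_s}\Delta_{\gamma^1\dots\gamma^s}\big).
\]
The sum is finite, and $\CT$ is taken in the variables $e^{\bar a_j}$.
\end{Theorem}

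The terms $\Delta_\gamma$ are given by Theorem~\ref{thm:main}. If $r$ is prime to $c_1H$, then $U$ does not involve the second Chern classes, so only the algebraic case of Corollary~\ref{cor:prime} is needed.

As an illustration take $X=\PP^1\times\PP^1$, $c=(2,f,1)$, $v=0$ and $H$ near $f$. Only $s=1$ occurs. Put $a=a_1-a_2$ and $\xi_1-\xi_2=jf$. The sum of the two terms with $n_1+n_2=1$ is $-e^{-ja}(10+16[a]^{-2}-4j\coth\frac a2)$. Summing over odd $j>0$ and taking the residue gives $\chi^H_c(0)=1$, as it should, since the moduli space is $\PP^1$.

The rest of this section proves Theorem~\ref{thm:rational}.

\subsection{Local functionals}
{\it Tautological classes\/} are $\Q$-linear combinations of products of the line bundles $\lambda_\E(v')$ and the Adams operations $\psi^j(\pi_!(\E\otimes v'))$, for $j\in\Z$ and $v'\in K(X)$. A {\it functional\/} is a linear form on them which vanishes on classes of nonzero weight under scalar automorphisms. As $X$ is rational, the class of the diagonal in $K(X\times X)$ is a sum of exterior products. So $N$ is a sum of products of tautological classes of the summands, and $*$ is an associative product on functionals.

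The {\it descendants\/} are the classes $\ch_j(\pi_!(\E\otimes v'))$ with $j\ge1$. Let $\E^0$ be the formal twist of $\E$ by $e^{-\nu}$, where $\nu:=c_1(\E|_{\mathrm{pt}})/r$. The Chern character of a tautological class of weight $0$ is a power series in the descendants of $\E^0$. By taking combinations of Adams operations we can approximate every such series to any order. A functional is {\it local\/} if it is given by a linear form on these series which vanishes in large degrees. For a class $\gamma$ of rank one, the functional $x_\gamma$ of the stack of all torsion free sheaves of class $\gamma$ is local by Riemann-Roch.

\begin{Lemma}\label{lem:bracket}
If $\phi_1,\phi_2$ are local, then so is their commutator, and
\[
 [\phi_1,\phi_2](F)=\Res_{a_1=a_2}\ (\phi_1\otimes\phi_2)\Big(F(\E_1^0e_1\oplus\E^0_2e_2)/\Wedge N^\vee\Big)\,da_1 .
\]
\end{Lemma}

\begin{proof}
Let $F$ be tautological of weight $0$. By locality the function under the residue is rational in $e_1/e_2$, with poles only at $0,1,\infty$. Its constant terms at $\infty$ and at $0$ are $(\phi_1*\phi_2)(F)$ and $(\phi_2*\phi_1)(F)$. This gives the formula. The order of the pole at $1$ is bounded independently of $F$, so the commutator is local.
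\end{proof}

Thus every Lie monomial in local functionals is an iterated residue. On Laurent series with poles only along the diagonals, these iterated residues satisfy the same linear relations as the Lie monomials: the Jacobi identity is Cauchy's theorem.

A {\it test function\/} over a field containing $\Q$ is an expression $F=F_0\exp(A)$. Here $F_0$ is a polynomial in the descendants of $\E^0$, and $A$ is a possibly infinite linear combination of them. An example is $\ch\lambda_{\E^0}(v)$. Define $\Delta_\gamma(F)$ by the Riemann-Roch integral for $\Delta_\gamma$, with $F$ in place of $\ch\lambda_\E(v)$. Along an orbit in $\mathcal T(\beta)$ it has the form $R(d)y^d$, where $y_\alpha=y(a_\alpha-\bar a)$ for one power series $y(z)=1+\ell z+\cdots$. We call $\ell$ the {\it level\/} of $F$.

If $\ell\ne0$, then $1-y_\alpha/y_{\alpha'}$ is a unit times $a_\alpha-a_{\alpha'}$. So $\cP_\beta\Delta_\gamma(F)$ is defined. It is a polynomial in $\ell^{-1}$ and finitely many coefficients of $A$. Its degree in $\ell^{-1}$ is bounded in terms of $\beta$ and $F_0$.

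A sheaf of class $\beta$ is semistable for $\succ$ if and only if it is slope semistable for $f+tH$, with $t>0$ small depending on $\beta$ (see \cite[\S5.3]{HuL}, \cite{Y}). Its restriction to a general fibre is then semistable, so $\mu_f(\beta)\in\Z$. Let $\delta^f_\beta$ be the functional of the stack of these sheaves. Following Joyce \cite{J}, define $\epsilon_\beta$ by
\[
 1+\sum\delta^f_\beta=\exp\Big(\sum\epsilon_\beta\Big),
\]
where the sums run over the classes with a fixed value of $(\mu_f,\mu_H)$.

\begin{Proposition}\label{prop:fibre}
The functional $\epsilon_\beta$ is local, and $\epsilon_\beta(F)=\cP_\beta\Delta_\gamma(F)$ for every test function $F$ of nonzero level.
\end{Proposition}

Before proving this we check that it can be applied to several blocks at once.

\begin{Lemma}\label{lem:blocks}
Assume Proposition~\ref{prop:fibre} for $\beta_1,\dots,\beta_s$. Let $F'$ be a product of test functions of the $\E_j$ and of a test function of $\bigoplus\E^0_je^{\bar a_j}$. Then
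\[
 (\epsilon_{\beta_1}\otimes\dots\otimes\epsilon_{\beta_s})\big(F'/\Wedge N^\vee\big)
 =\cP_{\beta_1}\cdots\cP_{\beta_s}\Delta_{\gamma^1\dots\gamma^s}(F'),
\]
provided that the level of each block, including the contribution of $N$, is nonzero as a function of $\bar a_1,\dots,\bar a_s$.
\end{Lemma}

\begin{proof}
The logarithm of $1/\Wedge N^\vee$ consists of a scalar, a part linear in the descendants of the $\E_j^0$, and a part bilinear in those of two different blocks. Multiply the bilinear part by a variable $\zeta$. Each Taylor coefficient in $\zeta$ is then a sum of products of test functions of nonzero level, and only finitely many of these contribute to either side. So the identity holds for power series in $\zeta$.

The left hand side is a polynomial in $\zeta$ by locality. On the Hilbert schemes the bilinear part is linear in $d$, because $f^2=0$. It has order at least $2$ in the differences $a_\alpha-\bar a_j$ and the cohomology classes. A factor $d_\alpha$ raises the pole order of a regularized sum by only one. So the right hand side is a polynomial in $\zeta$ too, and we may put $\zeta=1$.
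\end{proof}

\subsection{Proof of Proposition \ref{prop:fibre}}
We use induction on the rank $r$ of $\beta$, the case $r=1$ being trivial. We may assume that $l:=\mu_f(\beta)$ is an integer. In this subsection all classes have $\mu_f=l$, and all sheaves are torsion free and restrict to a sum of copies of $\oo(l)$ on a general fibre. The plan is to show that both sides of the proposition satisfy one recursion.

\subsubsection{The recursion from pairs}
Let $L=L_0(-N_0f)$, where $L_0$ is a line bundle with $L_0f=l$ and $N_0$ is large. Put $\V:=R\mathcal Hom_\pi(L,\E)$. Restriction to a general fibre shows that $\operatorname{Ext}^2(L,E)=0$ for all our sheaves. So the stack of pairs $s\colon W\otimes L\to E$ with $\dim W=1$ is quasi-smooth. We extend $*$ to products in which one factor carries $W$, by adding $W^\vee\otimes\V(\E_je_j)$ to $N$ for every other factor. Lemma~\ref{lem:bracket} remains valid, if we normalize such a factor by making $W$ trivial. Let $w$ be the functional of the pair with $E=0$.

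Choose $\mu_0\le\min(LH,\mu_H(\beta))$. Consider the sheaves all of whose Harder-Narasimhan factors for $\succ$ have $\mu_H\ge\mu_0$. In each class they have finitely many Harder-Narasimhan types, by \eqref{eq:disc}. So the sum of their functionals over all classes is
\[
 S=\prod_{\mu\ge\mu_0}\exp\Big(\sum_{\mu_H(\beta')=\mu}\epsilon_{\beta'}\Big),
\]
with the factors in decreasing order of $\mu$. The stack of pairs with such an $E$ is the total space of $W^\vee\otimes\V$, so its functional is $S*w$.

We stratify this stack. The locus $s=0$ is closed. If $s\neq0$, let $E_1$ be the saturation of the image of $s$. It has $\mu_f=l$ and $\mu_H\ge\mu_0$, so $E$ satisfies our condition if and only if $E/E_1$ does. If $s=0$, put $E_1=0$. We filter the pair by $W\otimes L\to E_1$, followed by the Harder-Narasimhan filtration of $E/E_1$ for a polarization $f+tH$ with $t$ small.

For $s\ne0$ this is the filtration of the flat family $\operatorname{coker}s$ by its torsion and its Harder-Narasimhan filtration, so its type is upper semicontinuous. There is no nonzero morphism of pairs from an earlier factor to a later one. As usual, these two facts and the properness of Quot schemes show that we have a $\Theta$-stratification. The pairs of rank one with $s\ne0$ have projective moduli spaces, and Theorem~\ref{thm:NAL} in rank one shows that their functional is $[x_\gamma,w]$. Hence Theorem~\ref{thm:NAL} gives
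\[
 S*w=(w+[R_0,w])*S,\qquad R_0:=\sum_{\mu_H(\gamma)\ge\mu_0}x_\gamma .
\]
Write $S=S_+S_-$, where $S_+$ contains the factors with $\mu\ge\mu_H(\beta)$. Then $S_+^{-1}(w+[R_0,w])S_+=S_-wS_-^{-1}$, and the right hand side has no component of class $\beta$. With the notation $w\cdot(\phi_1\cdots\phi_s):=[\cdots[w,\phi_1],\dots,\phi_s]$ this says
\begin{equation}\label{eq:pair}
 w\cdot\big((1-R_0)S_+\big)_\beta=0 .
\end{equation}
One term of this finite sum is $[w,\epsilon_\beta]$. The others are local by induction and Lemma~\ref{lem:bracket}. Let $\chi_0$ be the rank of $\V$ in class $\beta$; it grows linearly with $N_0$. If $\chi_0\ge1$ and $F$ does not involve $W$, then $(\epsilon_\beta*w)(F)=\epsilon_\beta(F)$ and $(w*\epsilon_\beta)(F)=0$. So $\epsilon_\beta$ is local.

\subsubsection{The same recursion for regularized sums}
Consider the completed free associative algebra on symbols $x_\gamma$, and let $R$ be the sum of all of them. By induction on the length of words there is a unique factorization
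\[
 \exp(R)=\prod_\mu\exp\Big(\sum_{\mu_H(\beta')=\mu}\mathfrak p_{\beta'}\Big)
\]
in decreasing order of $\mu$, where $\mathfrak p_{\beta'}$ is a Lie series of class $\beta'$. To a Lie series with tame coefficients we assign a {\it regularized value}: for each monomial we take the regularized sum and then the iterated residue. This does not depend on the way the series is written, as long as the regularized sums have poles only along diagonals.

By \eqref{eq:Reineke} and the logarithmic series, the coefficient of $x_{\gamma_1}\cdots x_{\gamma_r}$ in $\mathfrak p_\beta$ is a sum over the ways to cut the word. Cuts of the first kind are at places with $\varpi_i>0$, and cuts of the second kind at places with $\varpi_i=0$. So this coefficient is tame. A term in which some place $i$ is not cut does not depend on $\varpi_i$, and its regularized sum is zero. What remains is $(-1)^{r-1}u(\gamma)$. By the Dynkin-Specht-Wever lemma we may replace each word by $\frac1r[\cdots[x_{\gamma_1},x_{\gamma_2}],\dots,x_{\gamma_r}]$. Hence the regularized value of $\mathfrak p_\beta$ is $\cP_\beta$.

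Write $\exp(R)=\widetilde S_+\widetilde S_-$ as before. Then $(\exp(-R)\widetilde S_+)_\beta=(\widetilde S_-^{-1})_\beta=0$, and therefore
\begin{equation}\label{eq:formal}
 \big((1-R_0)\widetilde S_+\big)_\beta=\big((R-R_0)\widetilde S_+\big)_\beta
 -\sum_{j\ge2}\frac{(-1)^j}{j!}\big(R^j\widetilde S_+\big)_\beta .
\end{equation}
The left hand side is a finite sum of products of tame series, so it is tame. The coefficients of the last sum are invariant under moving $f$ from the first letter to the second. So this sum is tame with regularized value $0$, and the remaining term is tame as well.

We apply $w\,\cdot$ to \eqref{eq:formal} and evaluate on $\nu^jF$, with $W$ trivial and $j\ge0$. The factor $1/\Wedge\V^\vee$ changes $y_\alpha$ to
\[
 y_\alpha=y(a_\alpha-\bar a)/(1-e^{-a_\alpha}).
\]
Now $y_\alpha^{-1}-y_{\alpha'}^{-1}$ is a unit times $a_\alpha-a_{\alpha'}$. So all poles lie on $a_\alpha=a_{\alpha'}$ or $a_\alpha=0$, and regularized values are well defined.

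On each orbit, $((R-R_0)\widetilde S_+)_\beta$ is supported in a half space $d_1\le d_0$, where $d_0\to-\infty$ as $\mu_0\to-\infty$. Its rational function is therefore $O(y_1^{d_0})$ as $y_1\to\infty$. The innermost residue is at $a_1=0$, where $y_1$ has a pole. So it vanishes for $\mu_0\ll0$. We conclude that the regularized value of $w\cdot((1-R_0)\widetilde S_+)_\beta$ on $\nu^jF$ is zero.

\subsubsection{Comparison}
We compare this with \eqref{eq:pair} term by term. The level of each block has a pole where the mean of the block is $0$, so it is nonzero. By induction and Lemma~\ref{lem:blocks}, all terms with more than one block agree. Hence the terms with one block agree too. Write $\epsilon'(F):=\cP_\beta\Delta_\gamma(F)-\epsilon_\beta(F)$. We have shown that
\[
 \Res_{a=0}\ a^j\,\epsilon'\big(F/\Wedge(\V(\E^0)^\vee e^{-a})\big)\,da=0\qquad\text{for all }j\ge0 .
\]
So the function $\epsilon'(F/\Wedge(\V(\E^0)^\vee e^{-a}))$ is regular at $a=0$. Put $t=1/(e^a-1)$. Then
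\[
 1/\Wedge(\V^\vee e^{-a})=(1+t)^{\chi_0}\exp\Big(\sum_{i\ge1}g_i(t)\ch_i(\V)\Big),
\]
where the $g_i$ are polynomials without constant term and $g_1=-t$. The exponential changes the level from $\ell$ to $\ell-t$. So our function has the form
\[
 (1+t)^{\chi_0}\,(\ell-t)^{-n_0}\,g(t),
\]
where $g$ is a polynomial with $g(0)=\ell^{n_0}\epsilon'(F)$, and $n_0$ does not depend on $N_0$. It is regular at $t=\infty$. If $N_0$ is so large that $\chi_0>n_0$, this forces $g=0$. Hence $\epsilon'(F)=0$.\qed

\subsection{From the chamber of the ruling to an arbitrary polarization}
Put $H_t:=(1-t)f+tH$ for $0<t\le1$. Let $>$ be the ordering by slope or by reduced Hilbert polynomial for $H_t$. Define $U^>$ by \eqref{eq:U}, with the step functions taken for this ordering. We only consider classes $\beta_j$ with $\mu_f(\beta_j)\in\Z$ and $\disc(\beta_j)\ge0$.

\begin{Lemma}\label{lem:finite}
The decompositions of $c$ with $U^>\ne0$ lie in a finite set independent of $t$, which is empty if $\disc(c)<0$. For small $t$ their terms all have the same $(\mu_f,\mu_H)$.
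\end{Lemma}

\begin{proof}
Use the notation of \eqref{eq:disc}, and put $l_j:=\mu_f(\beta_j)$ and $\varpi_i:=\sum_{j\le i}r_j\bxi_jH_t$. If $U^>\neq0$, then $\beta_i\succ\beta_{i+1}$ implies $\varpi_i\le0$, and $\beta_i\prec\beta_{i+1}$ implies $\varpi_i\ge0$. Let $\bxi_j^\perp$ be the projection of $\bxi_j$ to the negative definite space $\langle f,H\rangle^\perp$. After summation by parts, \eqref{eq:disc} becomes
\begin{multline*}
 \frac{\disc(c)}r=\sum_j\frac{\disc(\beta_j)}{r_j}-\sum_jr_j(\bxi_j^\perp)^2\\
 +\frac{H_t^2}{(H_tf)^2}\sum_jr_j(\bxi_jf)^2+\frac2{H_tf}\sum_i|l_i-l_{i+1}|\,|\varpi_i| .
\end{multline*}
All four terms are nonnegative, so each is bounded.

If $\max_i\varpi_i>0$, then at the last index where it is attained we have $\mu_{H_t}(\beta_i)>\mu_{H_t}(\beta_{i+1})$. Since $\beta_i\succ\beta_{i+1}$ is excluded there, $l_i\ne l_{i+1}$. The same applies to a negative minimum. So the last term bounds all $\varpi_i$, and they vanish if all $l_j$ are equal. This proves finiteness, uniformly for $t$ away from $0$. Finally $H_t^2/(H_tf)^2\to\infty$ as $t\to0$, so for small $t$ all $l_j$ are equal.
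\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
In the completed free algebra on symbols $z_\beta$, let $g$ be the product of the factors $\exp(\sum z_\beta)$, one for each value of $(\mu_f,\mu_H)$, in decreasing order. The coefficient of a word in $g$ is the proportion of $\varsigma\in\mathfrak S_s$ for which it is decreasing for $\succ_\varsigma$. Factor $g$ with respect to $>$. Then \eqref{eq:Reineke} gives
\[
 g^>_c=\sum U^>(\beta_1,\dots,\beta_s)\,z_{\beta_1}\cdots z_{\beta_s},
\]
which is a finite sum by Lemma~\ref{lem:finite}.

We claim that the substitution $z_\beta\mapsto\epsilon_\beta$ sends $g^>_c$ to the functional $\delta^>_c$ of the stack of semistable sheaves. For the slope ordering and small $t$, both are $\delta^f_c$, by Lemma~\ref{lem:finite} and the definition of $\epsilon_\beta$. Now let $t$ be equal or close to $t_0$. On the finitely many classes involved, the Gieseker ordering for $H_t$ refines the slope ordering for $H_{t_0}$. So the $g^>$ for these two orderings satisfy the Harder-Narasimhan relation. The $\delta^>$ satisfy it too, by \S\ref{subsec:NAL}. By induction on the rank, the difference between the image of $g^>_c$ and $\delta^>_c$ is the same for both orderings. Thus it is independent of $t$, and the claim follows.

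For $t=1$ we obtain
\[
 \chi^H_c(v)=\sum U(\beta_1,\dots,\beta_s)\,(\epsilon_{\beta_1}*\dots*\epsilon_{\beta_s})(\lambda_\E(v)).
\]
Each product is the constant term of the rational function on the left hand side of Lemma~\ref{lem:blocks}. If the $l_j$ are not all equal, the level of the $j$-th block is a constant plus $\sum_{i\ne j}r_i(l_j-l_i)\coth\frac12(\bar a_j-\bar a_i)$, which is nonzero. If they are all equal, the level is $-Df$. In that case all $\beta_j$ have the same $\mu_H$, by the proof of Lemma~\ref{lem:finite}. So $\chi(\beta_j\otimes v')=0$, and by locality the product is a polynomial in the parameter of the perturbation $v+tv'$. This justifies the limit when $Df=0$. Proposition~\ref{prop:fibre} and Lemma~\ref{lem:blocks} now give the theorem.
\end{proof}

\end{document}
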